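\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bbm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\def\z{\mathbb Z}
\def\R{\mathbb R}
\def\p{\mathbb P}
\def\e{\mathbb E}
\def\C{\mathcal C}
\def\K{\mathcal K}
\def\F{\mathscr F}
\def\G{\mathscr G}
\def\eps{\varepsilon}
\def\Var{\mathrm{Var}}
\newcommand{\1}{\mathbbm{1}}

\title[A central limit theorem for critical percolation clusters]{A central limit theorem for critical percolation clusters above dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the fluctuations of a large critical cluster of Bernoulli bond percolation on $\z^d$, the interacting model whose mean-field version is the range of a tree-indexed random walk. Assume that $d>6$ and that the two-point function is of order $|x|^{2-d}$, as is known for the nearest-neighbour lattice when $d\ge 11$ and for sufficiently spread-out lattices when $d\ge7$. Condition the cluster to have exactly $n$ vertices, or exactly $n$ edges. We prove that every local statistic of the cluster satisfies a central limit theorem (CLT) at scale $\sqrt n$, with convergence of all moments, and we determine when the limiting variance vanishes. This covers the number of occupied sites, the number of independent cycles, the perimeter and all pattern counts. The main step is the construction of a martingale corrector by a compactness argument that needs no small parameter.
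\end{abstract}

\maketitle

\section{Introduction}

The number of sites visited by a random walk on $\z^d$ has Gaussian fluctuations when $d\ge3$. This is due to Jain and Pruitt~\cite{JP}, and Le Gall and Rosen~\cite{LGR} found the limit laws for stable walks. Both works rest on the independence of increments, which is lost for a branching random walk (BRW), that is, a walk indexed by a critical Galton--Watson tree. Le Gall and Lin~\cite{LGL} showed that the range of a BRW grows linearly when $d\ge5$. Recently, Bai and Hu~\cite{BH} proved a CLT for a stationary version of this range, on the Kesten tree with geometric offspring, when $d>16$. They conjecture that the variance is linear for all $d\ge7$, and they raise the question of a CLT when the tree is conditioned on its size.

Much of the interest in the range of a BRW comes from its role as the mean-field model of a critical percolation cluster. Above dimension six the two objects have the same scaling limit, see Hara and Slade~\cite{HS}, Blanc-Renaudie and Hutchcroft~\cite{BRH} and \cite{CCHS2,CCFK}. They also have comparable hitting probabilities, see \cite{ASS,Sch}. A percolation cluster, however, has no underlying Galton--Watson tree, since each of its branches must avoid all the others.

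Less is known about the lattice-scale statistics of a large critical cluster. To first order they are described by the incipient infinite cluster (IIC), see J\'arai~\cite{Jar} for $d=2$ and \cite{RW} for high dimensions. The pattern theorems of Madras~\cite{Mad} and of van der Hofstad and Kager~\cite{HK} give linear lower bounds on pattern counts and the concentration of certain ratios. CLTs are known for functionals of the whole configuration in a box (see Penrose~\cite{Pen}), and for additive functionals of conditioned Galton--Watson trees (see Janson~\cite{Jan}). To our knowledge, no CLT for general local statistics of a single critical cluster is available in any dimension $d\ge 2$. In this work we prove one, with the cluster conditioned on its exact size, throughout the mean-field regime $d\ge 7$.

Specifically, write $|x|$ for the supremum norm, $\Lambda_r(x):=\{y\in\z^d:|y-x|\le r\}$ and $\Lambda_r:=\Lambda_r(0)$. Equip $\z^d$ either with the nearest-neighbour edges, in which case $r_0:=1$, or with all edges $\{x,y\}$ such that $0<|x-y|\le r_0$. Let $\Delta$ be the degree. Under $\p_p$ each edge is open with probability $p$, independently, and $\omega$ is the graph of open edges. Let $\C$ be the cluster of the origin, viewed as a graph, and let $\p:=\p_{p_c}$. Our only assumption is
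\begin{equation}\label{eq:assumption}
d>6\qquad\text{and}\qquad \p(0\leftrightarrow x)\asymp G(x):=(1+|x|)^{2-d}.
\end{equation}
It holds for the nearest-neighbour lattice when $d\ge11$ \cite{Hara,FH}, and for every $d>6$ when $r_0$ is large \cite{HHS}. Under \eqref{eq:assumption} the IIC measure $\nu:=\lim_{|x|\to\infty}\p(\,\cdot\mid 0\leftrightarrow x)$ exists \cite{CCHS}.

For a subgraph $K$ of the lattice, $\#K$ is its number of vertices, and $K\cap\Lambda$ is the subgraph that it induces on its vertices in $\Lambda$. A \emph{local statistic} is a function of finite subgraphs of the form
\begin{equation}\label{def-F}
F(K)=\sum_{x\in K}f_x(K),\qquad f_x(K):=f\big((K-x)\cap\Lambda_r\big),
\end{equation}
where $r\ge r_0$ is an integer and $f$ is an arbitrary real function. Its density is $\nu(F):=\e_\nu[f(\C\cap\Lambda_r)]$.

Let $\|K\|$ denote, once and for all, either the number of vertices or the number of edges of $K$. Both are local statistics. Let $\C^{(n)}$ be distributed as $\C$ under $\p(\,\cdot\mid\|\C\|=n)$, and let ${\tt g}_\kappa$ have law $\mathcal N(0,\kappa)$. Here is our main result.

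\begin{theorem}\label{T:main}
Assume \eqref{eq:assumption}. Let $F$ be a local statistic and $m:=\nu(F)/\nu(\|\cdot\|)$. There is a constant $\kappa\in[0,\infty)$ such that, for every continuous function $\varphi$ of at most polynomial growth,
\begin{equation}\label{eq:main}
\e\Big[\varphi\Big(\frac{F(\C^{(n)})-mn}{\sqrt n}\Big)\Big]\to\e[\varphi({\tt g}_\kappa)],\qquad n\to\infty.
\end{equation}
In particular $\e[F(\C^{(n)})]=mn+o(\sqrt n)$ and $\Var(F(\C^{(n)}))/n\to\kappa$. Moreover,
\begin{equation}\label{eq:positive}
\kappa=0\quad\Longleftrightarrow\quad\sup_K\big|F(K)-m\|K\|\big|<\infty,
\end{equation}
where the supremum is over all finite connected subgraphs.
\end{theorem}

Call $F$ \emph{centered} if $\nu(F)=0$. Replacing $F$ by $F-m\|\cdot\|$, we assume from now on that the statistic in Theorem~\ref{T:main} is centered. For $\phi\in C_c^\infty((\frac12,2)\times\R)$, put
\[
\psi_n(\theta):=\e\Big[e^{i\theta\|\C\|}\,\phi\Big(\frac{\|\C\|}n,\frac{F(\C)}{\sqrt n}\Big)\Big].
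\]
By Fourier inversion, \eqref{eq:main} will follow once we find $a>0$ and $\kappa\ge0$ such that
\begin{align}
&\sqrt n\,\psi_n(u/n)\to a\int_0^\infty e^{iuv}\,\e[\phi(v,\sqrt v\,{\tt g}_\kappa)]\,\frac{dv}{v^{3/2}},&& u\in\R;\label{cond-a}\\
&\p\big(\#\C\le4n,\ |F(\C)|>L\sqrt n\big)\lesssim_k n^{-1/2}L^{-k},&& L,k\ge1;\label{cond-b}\\
&|\psi_n(\theta)|\lesssim_\phi n^{-1/2}(1+n|\theta|)^{-2},&&|\theta|\le\pi.\label{cond-c}
\end{align}

As in \cite{BH}, we explore in depth-first order. Following the idea of Gordin~\cite{Gor}, we write $F(\C)$ as the terminal value of a martingale. Its increment at an edge $e$ should be the expected contribution to $F$ of everything that $e$ attaches to the cluster. The main difficulty is that this piece has infinite expected volume, so the expectation makes sense only through cancellations. We define it for $p<p_c$ and show that it solves a linear equation with a compact operator. If it were unbounded as $p\uparrow p_c$, a normalized limit would be a nonzero solution of the homogeneous equation, and we exclude this by the uniqueness of the IIC. The resulting corrector is given in Proposition~\ref{P:corrector}.

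\begin{remark}
(i) By \eqref{eq:positive}, $\kappa>0$ as soon as $F$ takes arbitrarily distant values on connected graphs of equal size. Comparing a segment with a ladder, a comb or a box gives this for the number of independent cycles, the number of leaves and the number of sites in the outer boundary. It also gives it for the number of sites occupied by a cluster with $n$ edges, which is the counterpart of the range of a BRW with $n$ steps.

(ii) The corrector is measured with a weight $|x|^{-\beta}$, where $4<\beta<d-2$. The first inequality makes the weight summable over a four-dimensional cluster, and the second gives compactness. Such a $\beta$ exists exactly when $d\ge7$, the range of dimensions conjectured in \cite{BH} for linear variance. We make no claim about $d\le6$, or about the BRW itself. For the nearest-neighbour lattice with $7\le d\le10$, the theorem is conditional on \eqref{eq:assumption}.

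(iii) The centering $mn$ is accurate to $o(\sqrt n)$, although the convergence to the IIC that we use comes with no rate.

(iv) Along the way we obtain the normalization $\p(\|\C\|=n)\sim an^{-3/2}$. For the number of vertices, Hara and Slade~\cite{HS} proved this on the nearest-neighbour lattice with $d$ sufficiently large.

(v) Several tools are classical. One linear combination of the numbers of open and closed edges is a martingale with no correction, a fact behind \cite{AKN}. Reading cluster sizes from the excursions of an exploration follows Aldous~\cite{Ald}. Extracting independent Bernoulli variables to prove a local limit theorem goes back to McDonald~\cite{McD}, and exchanging patterns to Kesten~\cite{Kes}; see also \cite{Mad,HK} and the ``bad points'' of \cite{BH}.
\end{remark}

The paper proceeds as follows. Section~\ref{s:pre} gathers estimates on $\C$, and Section~\ref{s:corrector} constructs the corrector. We prove \eqref{cond-a} in Section~\ref{s:kappa}. In Section~\ref{s:exact} we prove \eqref{cond-b} and \eqref{cond-c} and deduce \eqref{eq:main}. Section~\ref{s:positive} proves \eqref{eq:positive}.

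We write $A\lesssim B$ if $A\le cB$ for a constant $c$ depending only on the lattice and on $F$; further dependence is shown by subscripts. An oriented edge is written $e=(e^-,e^+)$. An edge \emph{touches} a set if it has an endpoint in it. We write $\C^K(y)$ for the cluster of $y$ after deleting the vertices of $K$, which is empty if $y\in K$. A \emph{cylinder function} is a function of finitely many edges.

\section{Preliminaries}\label{s:pre}

\subsection{Known results}
Let $\tau_p(x):=\p_p(0\leftrightarrow x)$ and $\chi_p:=\e_p[\#\C]$. Assumption \eqref{eq:assumption} implies the triangle condition. By Aizenman and Newman~\cite{AN}, Barsky and Aizenman~\cite{BA}, and Kozma and Nachmias~\cite{KN} (see also \cite{HH}), for $p<p_c$ and $n,R\ge1$,
\begin{equation}\label{eq:known}
\chi_p\asymp(p_c-p)^{-1},\qquad\p(\#\C\ge n)\asymp n^{-1/2},\qquad\p(\C\not\subset\Lambda_R)\lesssim R^{-2}.
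\end{equation}
In particular $\C$ is a.s.\ finite. By Chatterjee, Chinmay, Hanson and Sosoe \cite[Theorem 1.1]{CCHS}, for every cylinder function $X$,
\begin{equation}\label{eq:IIC}
\lim_{R\to\infty}\ \sup_{I,Q}\ \big|\e[X\mid 0\leftrightarrow I\text{ in }\z^d\setminus Q]-\e_\nu[X]\big|=0.
\end{equation}
The supremum is over all $I,Q\subset\z^d\setminus\Lambda_R$ for which the conditioning event has positive probability. (Their theorem is stated for arbitrary sequences of such sets, which is equivalent.)

We often \emph{mark} each edge with probability $\eps\in[0,\frac12]$, independently of everything else. Let $\omega'$ be the graph of open unmarked edges and $\C'$ its cluster of the origin. Under $\p$, the graph $\omega'\subset\omega$ is a percolation with parameter $q:=(1-\eps)p_c$. The BK inequality applies on this enlarged product space \cite{Rei}. For $S\subset\z^d$, put
\[
\chi(S):=\sup_z\sum_{x\in S}\tau_q(x-z).
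\]
We use two cases: $\chi(\z^d)=\chi_q\asymp1/\eps$ when $\eps>0$, and $\chi(\Lambda_R)\lesssim R^2$ when $\eps=0$.

\subsection{Estimates on $\C$}
For $s\ge1$, define
\[
w_s(x):=s^{1/2}(s+|x|)^{-9/2},\qquad\Gamma^s_x(K):=\sum_{b\in K}w_s(b-x).
\]
We omit $s$ when $s=1$, and we omit $K$ when $K=\C$. Note that $\Gamma_x(K)\ge1$ for $x\in K$, and that $G(x)\le(1+|x|)^{-1/2}w(x)$ because $d\ge7$.

\begin{lemma}\label{lem:moments}
For every integer $k\ge1$, uniformly in $s$, $\eps$, $S$ and $x$,
\begin{equation}\label{eq:moments}
\e\Big[\sum_{x\in\C'\cap S}(\Gamma^s_x)^k\Big]\lesssim_k\chi(S),\qquad\e[\Gamma_x\1_{\{x\in\C\}}]\lesssim G(x).
\end{equation}
\end{lemma}

\begin{proof}
Let $g_s(x):=s^{1/2}(s+|x|)^{-5/2}$. Since $2<\frac52<\frac92<d$, summing over dyadic annuli gives, uniformly in $s$,
\begin{equation}\label{eq:conv}
G*w_s\lesssim g_s,\qquad G*g_s\lesssim1,\qquad\text{and clearly}\quad g_s^2\le w_s.
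\end{equation}
By translation, the first expectation equals $\sum_{x\in S}\e[(\Gamma_0^s)^k\1_{\{-x\in\C'\}}]$. We use the tree-graph argument of \cite{AN}. If $b_1,\dots,b_k\in\C$, they are joined to $0$ by an open tree. This tree consists of $2k-1$ edge-disjoint, possibly trivial, paths, arranged as a binary tree with root $0$ and leaves $b_i$. Stop an $\omega'$-path from $-x$ to $0$ at its first vertex $z$ on the tree. Apply the BK inequality, and sum over $x$ and then over $z$. We obtain $\chi(S)$ times a finite sum of tree diagrams. In each diagram the leaves carry the weight $w_s$, one line carries $G*G$, and the other lines carry $G$.

Call a line together with everything beyond it a branch. By \eqref{eq:conv} and induction from the leaves, a branch starting at $y$ has value $\lesssim_k g_s(y)$ if it does not contain the special line, and $\lesssim_k1$ if it does. This proves the first bound.

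Similarly, the second expectation is $\lesssim\sum_zG(z)G(x-z)g_1(x-z)$. This is $\lesssim G(x)$, since $G(y)g_1(y)=(1+|y|)^{-d-1/2}$.
\end{proof}

We now introduce the truncation used throughout the paper.

\begin{definition}
If deleting an edge $b$ disconnects $\C$, the component not containing $0$ is a \emph{fringe}, with \emph{bridge} $b$. A vertex $x\in\C$ is \emph{$(r,\ell)$-good} if some fringe with at most $\ell$ vertices contains $\C\cap\Lambda_r(x)$.
\end{definition}

For $\widetilde\omega\subset\omega$, let $\C_R(x,\widetilde\omega)$ be the cluster of $x$ in $\widetilde\omega\cap\Lambda_R(x)$. A self-avoiding open path with both ends in a fringe stays in that fringe. Hence, if $x$ is $(r,\ell)$-good and $R=r_0\ell$,
\begin{equation}\label{eq:local}
\C_R(x,\widetilde\omega)\text{ and the cluster of $x$ in $\widetilde\omega$ agree on }\Lambda_r(x).
\end{equation}

\begin{lemma}\label{lem:good}
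For every $r$ there are $c_r<\infty$ and numbers $\eta_r(\ell)$, tending to $0$ as $\ell\to\infty$, such that for all $\eps$ and $S$,
\[
\e\big[\#\{x\in\C'\cap S: x\text{ is not $(r,\ell)$-good}\}\big]\le c_r+\eta_r(\ell)\chi(S).
\]
\end{lemma}

\begin{proof}
Let $x\in\C'$ be a vertex that is not good. Suppose first that no fringe contains $\C\cap\Lambda_r(x)$. By Menger's theorem there are two edge-disjoint, possibly trivial, open paths from $0$ to $\Lambda_r(x)$. This has probability $\lesssim_rG(x)^2$, which is summable.

Otherwise let $T$ be the smallest such fringe, and let $z\in T$ be the endpoint of its bridge. There is an $\omega'$-path from $0$ to $z$ using no edge of $T$. By minimality, $T$ contains two edge-disjoint paths from $z$ to $\Lambda_r(x)$. Also $\#T>\ell$. By BK, this case has probability at most $\sum_z\tau_q(z)\pi(x-z)$, where $\pi(y):=\min\{c_r'G(y)^2,\p(\#\C>\ell)\}$. Take $\eta_r(\ell):=\sum_y\pi(y)$.
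\end{proof}

The next lemma is the only place where \eqref{eq:IIC} is used.

\begin{lemma}\label{lem:mixing}
Let $X,Y$ be cylinder functions with $\e_\nu[X]=0$, and let $Y_x$ be the translate of $Y$ by $x$. As $q\uparrow p_c$,
\begin{equation}\label{eq:mixing}
\e_q\Big[X\sum_{x\in\C}Y_x\Big]=o(\chi_q).
\end{equation}
Moreover, $\e_q[F(\C)]/\chi_q\to\nu(F)$ for every local statistic $F$.
\end{lemma}

\begin{proof}
Fix $\eta>0$. Choose $R$ so that $X$ depends only on edges inside $\Lambda_R$ and the supremum in \eqref{eq:IIC} is at most $\eta$. Put $\Lambda:=\Lambda_{R+r_0}$. For nonempty $I\subset\Lambda\setminus\Lambda_R$ and for $Q\subset\z^d\setminus\Lambda$, the event $\{0\leftrightarrow I\text{ in }\z^d\setminus Q\}$ has probability bounded below in terms of $R$. As $q\uparrow p_c$, we have $\C'=\C$ and $X(\omega')=X(\omega)$ with probability tending to one. Therefore, for $q$ close to $p_c$ and all such $I,Q$,
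\begin{equation}\label{eq:IICq}
\big|\e_q[X\mid0\leftrightarrow I\text{ in }\z^d\setminus Q]\big|\le2\eta.
\end{equation}

Work under $\p_q$. Let $Y$ depend on edges inside $\Lambda_{r'}$, and take $x$ with $\Lambda_{r'}(x)\cap\Lambda=\varnothing$. Let $Q$ be the set of vertices connected to $\Lambda_{r'}(x)$ in $\z^d\setminus\Lambda$, and reveal all edges touching $Q$. Let $I$ be the set of vertices at which an open path from $x$ can first enter $\Lambda$. Let $\mathcal A$ be the event that $I\neq\varnothing$ and that every open edge from $Q$ to $\Lambda$ ends in $I$. The revealed edges determine $Y_x$, $I$ and $\mathcal A$.

On $\mathcal A$, we have $0\leftrightarrow x$ if and only if $0\leftrightarrow I$ in $\z^d\setminus Q$. The latter event and $X$ depend only on unrevealed edges, so \eqref{eq:IICq} applies. If $0\leftrightarrow x$ and $\mathcal A$ fails, there are two edge-disjoint open paths from $\Lambda_{r'}(x)$ to $\Lambda$, which has probability $\lesssim_{r',R}G(x)^2$. Thus the left side of \eqref{eq:mixing} has modulus at most $2\eta\chi_q\sup|Y|+O(1)$, and \eqref{eq:mixing} follows.

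For the last claim, take $Y:=f(\C_{r_0\ell}(0,\omega)\cap\Lambda_r)$. By \eqref{eq:local} and Lemma~\ref{lem:good}, $\e_q[F(\C)]$ differs from $\e_q[\sum_{x\in\C}Y_x]$ by $\lesssim c_r+\eta_r(\ell)\chi_q$. By translation invariance and \eqref{eq:mixing}, the latter expectation equals $\e_q[Y\,\#\C]=(\e_\nu[Y]+o(1))\chi_q$. Finally $\e_\nu[Y]\to\nu(F)$ as $\ell\to\infty$.
\end{proof}

\section{Construction of the corrector}\label{s:corrector}

Let $F$ be centered. For $p\in[p_c/2,p_c)$, put $m_p:=\e_p[F(\C)]/\chi_p$ and
\[
F_p(K):=\big(F(K)-m_p\#K,\ \#K/\chi_p\big)\in\R^2.
\]
Then $\e_p[F_p(\C)]=(0,1)$, and $F_p(K)\to(F(K),0)$ as $p\uparrow p_c$ by Lemma~\ref{lem:mixing}. Superscripts $1$ and $2$ will denote coordinates. If $K$ and $B$ are vertex-disjoint and $e$ joins them, \eqref{def-F} gives, uniformly in $p$,
\begin{equation}\label{eq:additive}
|F_p(K\cup e\cup B)-F_p(K)-F_p(B)|\lesssim\#\{(y,x)\in K\times B:|x-y|\le r\}.
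\end{equation}

Let $K$ be a finite connected subgraph, and let $e$ be an oriented edge, not in $K$, with $e^-\in K$. Define
\[
U_p(K,e):=\e_p\big[F_p\big(K\cup e\cup\C^K(e^+)\big)\big]-F_p(K).
\]
This function is translation invariant and $0\le U_p^2\le1$. The obvious bound on $U^1_p$ is only $O(\chi_p)$. This section proves the following.

\begin{proposition}\label{P:corrector}
There is a sequence $p\uparrow p_c$ along which $U_p$ converges pointwise to a limit $U$, and
\begin{equation}\label{eq:U-bound}
|U_p(K,e)|\lesssim\Gamma_{e^-}(K).
\end{equation}
Moreover, there is a function $\delta$ with $\delta(R)\to0$ as $R\to\infty$ such that, whenever $R\ge 3r$ and $K$ and $\widetilde K$ agree on $\Lambda_R(e^-)$,
\begin{equation}\label{eq:U-cont}
|U(K,e)-U(\widetilde K,e)|\le\delta(R)\big(\Gamma_{e^-}(K)+\Gamma_{e^-}(\widetilde K)\big).
\end{equation}
\end{proposition}

\subsection{A linear equation and compactness}
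Let $K\ni0$ be a finite connected subgraph, and let $A$ be a set of edges that touch $K$ but are not in $K$. Denote by $[K,A]$ the event that $K$ is the cluster of $0$ in $\omega\setminus A$. List $A$ as $e_1,\dots,e_j$, according to a fixed order on all edges, with $e_i^-\in K$. Let $K_i$ be the cluster of $0$ in $\omega\setminus\{e_i,\dots,e_j\}$.

\begin{lemma}\label{lem:growth}
We have
\[
\e_p\big[F_p(\C)\,\big|\,[K,A]\big]=F_p(K)+p\sum_{i=1}^j\e_p\big[U_p(K_i,e_i)\,\big|\,[K,A]\big].
\]
\end{lemma}

\begin{proof}
On $[K,A]$ we have $K_1=K$ and $K_{j+1}=\C$. If $e_i$ is closed then $K_{i+1}=K_i$, and otherwise $K_{i+1}=K_i\cup e_i\cup\C^{K_i}(e_i^+)$. Conditioning on $[K,A]$ and $K_i$ reveals neither $e_i$ nor any edge that does not touch $K_i$. So the conditional mean of $F_p(K_{i+1})-F_p(K_i)$ is $pU_p(K_i,e_i)$.
\end{proof}

Let $N_p:=1+\sup_{K,e}|U_p(K,e)|/\Gamma_{e^-}(K)$, which is finite.

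\begin{lemma}\label{lem:compact}
\textup{(i)} The functions $U_p/N_p$ satisfy \eqref{eq:U-cont}, with $\delta$ independent of $p$.

\textup{(ii)} There is no sequence $p\uparrow p_c$ along which $N_p\to\infty$ and $U_p/N_p\to0$ pointwise.
\end{lemma}

\begin{proof}
If $e^+\in K$, then $U_p(K,e)=F_p(K\cup e)-F_p(K)$ is bounded and depends only on $K\cap\Lambda_{2r}(e^-)$. So suppose that $e^+\notin K$, and translate so that $e^+=0$.

Put $B:=\C^K(0)$. Conditioning on $B$ means conditioning on $[B,A]$, where $A=\{e_1,e_2,\dots\}$ is the set of edges between $B$ and $K$. Averaging Lemma~\ref{lem:growth} over $B$ gives
\[
(0,1)=\e_p\Big[F_p(B)+p\sum_iU_p(B_i,e_i)\Big].
\]
Hence
\begin{equation}\label{eq:linear}
U_p(K,e)=(0,1)+\e_p[\Xi_K],
\end{equation}
where
\[
\Xi_K:=F_p(K\cup e\cup B)-F_p(K)-F_p(B)-p\sum_iU_p(B_i,e_i).
\]
The graphs $B_i$ are subgraphs of the cluster of $0$, so the last sum involves $K$ only through its contacts with that cluster.

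Realize $\p_p$ by $\omega'$, so that all the $B_i$ are subgraphs of the critical cluster $\C$. Put
\[
\zeta_y:=\sum_{x\in\C\cap\Lambda_r(y)}\Gamma_x,\qquad Z_p:=\frac1{N_p}\Big(1+\max_{\widetilde B\subset\C,\ \tilde e}\frac{|U_p(\widetilde B,\tilde e)|}{\Gamma_{\tilde e^-}(\widetilde B)}\Big)\le1.
\]
By \eqref{eq:additive} and since $e_i^+\in K$,
\begin{equation}\label{eq:Xi}
|\Xi_K|\lesssim N_pZ_p\sum_{y\in K}\zeta_y.
\end{equation}
By \eqref{eq:moments}, $\e[\zeta_y]\lesssim G(y)=o(w(y))$ as $|y|\to\infty$. Using dominated convergence for the finitely many remaining $y$, we get, for any sequence of random variables $Z$ with values in $[0,1]$,
\begin{equation}\label{eq:compact}
Z\to0\text{ a.s.}\quad\Longrightarrow\quad\sup_y\frac{\e[Z\zeta_y]}{w(y)}\to0.
\end{equation}
Note also that $\sum_{y\in K}w(y)\asymp\Gamma_{e^-}(K)$.

If $K$ and $\widetilde K$ agree on $\Lambda_R(e^-)$, then $\Xi_K=\Xi_{\widetilde K}$ on $\{\C\subset\Lambda_{R-3r}\}$. So (i) follows from \eqref{eq:linear}--\eqref{eq:compact} with $Z=\1_{\{\C\not\subset\Lambda_{R-3r}\}}$.

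Along a sequence as in (ii), $Z_p\to0$ a.s., because $\C$ is finite. Then \eqref{eq:linear}--\eqref{eq:compact} give $N_p\lesssim1+o(N_p)$, a contradiction.
\end{proof}

\subsection{Vanishing of normalized limits}

\begin{lemma}\label{lem:liouville}
If $N_p\to\infty$ and $U_p^1/N_p\to V$ pointwise along a sequence $p\uparrow p_c$, then $V=0$.
\end{lemma}

\begin{proof}
The function $V$ is translation invariant and satisfies \eqref{eq:U-cont}. Moreover $|V(K,e)|\le\Gamma_{e^-}(K)$, and $V(K,e)=0$ when $e^+\in K$.

Fix $(K^*,e^*)$ with $0\in K^*$. Put $\mathcal E:=[K^*,\{e^*\}]$ and $X:=\1_{\mathcal E}-\nu(\mathcal E)$. Since $\e_p[F_p^1(\C)]=0$, Lemma~\ref{lem:growth} gives
\[
N_p^{-1}\,\e_p[XF_p^1(\C)]\to p_c\,\p(\mathcal E)V(K^*,e^*).
\]

We compute this limit in a second way. Mark the edges with a fixed probability $\eps>0$, and let $\mathcal N$ be the event that no edge touching $K^*$ is marked. On $\mathcal N$, the variable $X(\omega)=X(\omega')$ is a function of $\C'$. Given the marks, $\{\C'=K\}$ is the event $[K,A]$, where $A$ is the set of marked edges touching $K$. By Lemma~\ref{lem:growth},
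\[
\p(\mathcal N)\,\e_p[XF_p^1(\C)]=\e_p\Big[\1_{\mathcal N}X\Big(F_p^1(\C')+p\sum_iU_p^1(K_i,e_i)\Big)\Big].
\]
Divide by $N_p$ and let $p\uparrow p_c$. In the standard monotone coupling, the cluster at $p$ eventually equals the critical cluster. The integrand is dominated by a multiple of $\sum_{x\in\C'}\Gamma_x$, evaluated at $p_c$, which is integrable by \eqref{eq:moments}. Thus
\begin{equation}\label{eq:harmonic}
\p(\mathcal N)\,\p(\mathcal E)V(K^*,e^*)=\e\Big[\1_{\mathcal N}X\sum_iV(K_i,e_i)\Big].
\end{equation}
It remains to show that the right side tends to $0$ as $\eps\to0$.

Write $K_e:=K_i$ if $e$ is $e_i$ up to orientation. Edges with both ends in $\C'$ contribute nothing, whatever their orientation. When $e$ is marked, none of $\1_{\mathcal N}X$, $\C'$ and $K_e$ depends on its state. So the right side of \eqref{eq:harmonic} equals
\begin{equation}\label{eq:closed}
\frac1{1-p_c}\,\e\Big[\1_{\mathcal N}X(\omega')\sum_{e:\,e^-\in\C'}\1_{\{e\text{ marked and closed}\}}V(K_e,e)\Big].
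\end{equation}

Fix $r'\ge 3r$ and $\ell$, let $R:=r_0\ell$, and define a cylinder function of $\omega'$ by
\[
Y_e:=\1_{\{e\notin\omega'\}}V\big(\C_R(e^-,\omega'),e\big).
\]
Call $x\in\C'$ exceptional if it is not $(r',\ell)$-good, or if $\omega\neq\omega'$ inside $\Lambda_R(x)$. The expected number of exceptional vertices is at most $c_{r'}+(\eta_{r'}(\ell)+O_R(\eps))\chi_q$. Since $\C'\subset K_e\subset\C$, \eqref{eq:local} and \eqref{eq:U-cont} give, for each term in \eqref{eq:closed},
\[
|V(K_e,e)-Y_e|\le2\Gamma_{e^-}\big(\delta(r')+\1_{\{e^-\text{ exceptional}\}}\big).
\]
This bound is a function of $(\omega,\omega')$. Given $(\omega,\omega')$, each closed edge is marked with probability $\eps$. Now use \eqref{eq:moments}, the Cauchy--Schwarz inequality and $\eps\chi_q\lesssim1$. As $\eps\to0$, the error made by replacing $V(K_e,e)$ by $Y_e$ in \eqref{eq:closed} is $\lesssim\delta(r')+\eta_{r'}(\ell)^{1/2}+o(1)$.

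After this replacement, condition on $\omega'$. An edge $e\notin\omega'$ is marked and closed with probability $\eps(1-p_c)/(1-q)$. Unless $e$ touches $K^*$, this is independent of $\mathcal N$, which has conditional probability $1-O(\eps)$. So \eqref{eq:closed} becomes
\[
\frac\eps{1-q}\,\e_q\Big[X\sum_{x\in\C}\ \sum_{e:\,e^-=x}Y_e\Big]+O_{R,K^*}(\eps),
\]
which tends to $0$ by \eqref{eq:mixing}. Let $\ell\to\infty$ and then $r'\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:corrector}]
There are countably many pairs $(K,e)$, so we can choose $p\uparrow p_c$ along which $N_p$ converges in $[1,\infty]$ and $U_p/N_p$ converges pointwise. If $N_p\to\infty$, then $U_p/N_p\to0$ by Lemma~\ref{lem:liouville}, contradicting Lemma~\ref{lem:compact}(ii). Thus $N_p$ is bounded, which gives \eqref{eq:U-bound}. Lemma~\ref{lem:compact}(i) then gives \eqref{eq:U-cont}.
\end{proof}

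\section{Existence of $\kappa$: proof of \eqref{cond-a}}\label{s:kappa}

\subsection{The exploration martingale}
Order the $\Delta$ oriented edges out of each vertex in a translation invariant way. Initially only $0$ is discovered. A discovered vertex is \emph{active} until all its outgoing edges have been examined. At step $k$, take the most recently discovered active vertex and examine its first unexamined outgoing edge $e_k$. If $e_k$ is open, add it and its endpoint to the discovered graph. Call $e_k$ \emph{new} if its reversal was not examined earlier. The exploration lasts exactly $\Delta\#\C$ steps.

Let $(\F_k)$ be its filtration, and let $\K_k$ be the graph discovered after $k$ steps. The information at that time is the event $[\K_k,A_k]$, where $A_k$ is the set of unrevealed edges touching $\K_k$. Along the sequence of Proposition~\ref{P:corrector}, define
\[
M_k:=\lim_{p\uparrow p_c}\e_p\big[F_p(\C)\,\big|\,[\K_k,A_k]\big].
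\]
The limit exists by Lemma~\ref{lem:growth} and dominated convergence, using \eqref{eq:U-bound} and \eqref{eq:moments} in the monotone coupling. We have
\begin{equation}\label{eq:M-ends}
M_0=(0,1),\qquad M_{\Delta\#\C}=(F(\C),0),\qquad M_k^2\ge0,
\end{equation}
and Lemma~\ref{lem:growth} also gives
\begin{equation}\label{eq:M-boundary}
|M_k^1-F(\K_k)|\lesssim\e\Big[\sum_{x\text{ active at time }k}\Gamma_x\,\Big|\,\F_k\Big].
\end{equation}

Let $\C\ominus e$ be the cluster of $0$ in $\omega\setminus\{e\}$. Under $\p_p$ and given $\F_{k-1}$, suppose that $e_k$ is new. As in the proof of Lemma~\ref{lem:growth}, the means of $F_p(\C)$ with $e_k$ open and with $e_k$ closed differ by $\e_p[U_p(\C\ominus e_k,e_k)\mid\F_{k-1}]$. Passing to the limit,
\begin{equation}\label{eq:M-increment}
M_k-M_{k-1}=(\1_{\{e_k\in\omega\}}-p_c)D_k,\qquad D_k:=\1_{\{e_k\text{ new}\}}\,\e[U(\C\ominus e_k,e_k)\mid\F_{k-1}].
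\end{equation}
So $(M_k)$ is a martingale under $\p$, and $|D_k|\lesssim\e[\Gamma_{e_k^-}\mid\F_{k-1}]$.

For the rest of this section, explore independent copies $\C^{[1]},\C^{[2]},\dots$ of $\C$ one after another. Keep the notation $e_k,D_k,\F_k$ for the concatenated exploration, and let $W_k$ be the sum of the first $k$ increments \eqref{eq:M-increment}. Quantities attached to a vertex refer to its own copy.

Fix $t>0$ and put $k_N:=\lfloor\Delta tN^2\rfloor$. For an integer $\lambda$, call a vertex \emph{central} if it belongs to one of the first $\lambda N$ clusters and lies in $\Lambda_{\lambda\sqrt N}$. By \eqref{eq:known}, with probability at least $1-e^{-c\lambda/\sqrt t}-O(1/\lambda)$ for large $N$, one of these clusters has more than $tN^2$ vertices and all of them lie in $\Lambda_{\lambda\sqrt N}$. Hence
\begin{equation}\label{eq:central}
\lim_{\lambda\to\infty}\liminf_{N\to\infty}\p(\text{all vertices discovered by time $k_N$ are central})=1.
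\end{equation}
Lemmas~\ref{lem:moments} and \ref{lem:good} with $\eps=0$ give
\begin{gather}
\e\Big[\sum_{k:\,e_k^-\text{ central}}|D_k|^2\Big]\lesssim\e\Big[\sum_{x\text{ central}}\Gamma_x^4\Big]\lesssim\lambda^3N^2,\label{eq:central-moment}\\
\e\big[\#\{x\text{ central, not $(r',\ell)$-good}\}\big]\lesssim\lambda^3N^2\eta_{r'}(\ell)+c_{r'}\lambda N.\label{eq:central-good}
\end{gather}

\subsection{Convergence of the bracket}
We first deduce a law of large numbers along the exploration.

\begin{lemma}\label{lem:LLN}
The number of active vertices at time $k_N$ is $o_{\p}(N^2)$. For every local statistic $F$, centered or not,
\[
N^{-2}\sum_{x\text{ discovered by time }k_N}f_x(\C)\to t\,\nu(F)\qquad\text{in probability}.
\]
\end{lemma}

\begin{proof}
Call a discovered vertex $x$ unfinished if it is active, or if the discovered graph differs from its cluster on $\Lambda_r(x)$. Once the exploration enters a fringe, it examines all edges out of vertices of that fringe before doing anything else. So a fringe that has been entered but not exhausted contains the most recently discovered active vertex. Fringes containing a given vertex are nested. It follows that at most $\ell$ unfinished vertices are $(r,\ell)$-good. By \eqref{eq:central} and \eqref{eq:central-good}, there are $o_\p(N^2)$ unfinished vertices at time $k_N$.

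In particular, the number of discovered vertices is $tN^2+o_\p(N^2)$, so we may assume that $F$ is centered. By \eqref{eq:M-ends}, the sum in the statement equals $W^1_{k_N}+o_\p(N^2)$, up to the error \eqref{eq:M-boundary} for the current cluster. On the event in \eqref{eq:central} and for any $\mu>0$, this error is
\[
\lesssim\mu\,\#\{\text{active vertices}\}+\mu^{-1}\e\Big[\sum_{x\text{ central}}\Gamma_x^2\,\Big|\,\F_{k_N}\Big].
\]
So it is $o_\p(N^2)$ by \eqref{eq:central-moment}. On the same event, $W_{k_N}$ agrees with the martingale that keeps only the steps from central vertices. By \eqref{eq:central-moment}, $W_{k_N}=O_\p(N)$.
\end{proof}

\begin{lemma}\label{lem:bracket}
There is a deterministic $2\times2$ matrix $\Sigma$ such that, for all $t,\eta>0$, in probability,
\[
\frac{p_c(1-p_c)}{N^2}\sum_{k\le k_N}D_kD_k^{\mathsf T}\to t\Sigma,\qquad\frac1{N^2}\sum_{k\le k_N}|D_k|^2\1_{\{|D_k|>\eta N\}}\to0.
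\]
\end{lemma}

\begin{proof}
Fix $r'\ge3r$ and $\ell$, and let $R:=r_0\ell$. Define $\widehat D_k$ as $D_k$, with $\C\ominus e_k$ replaced by $\C_R(e_k^-,\omega\setminus\{e_k\})$. Both graphs are subgraphs of $\C$. By \eqref{eq:local}, they agree on $\Lambda_{r'}(e_k^-)$ when $e_k^-$ is $(r',\ell)$-good. Proposition~\ref{P:corrector}, the inequalities of Jensen and Cauchy--Schwarz, and \eqref{eq:central-moment}--\eqref{eq:central-good} give
\begin{equation}\label{eq:D-approx}
\limsup_{N\to\infty}N^{-2}\,\e\Big[\sum_{k:\,e_k^-\text{ central}}|D_k-\widehat D_k|^2\Big]\lesssim\lambda^3\big(\delta(r')^2+\eta_{r'}(\ell)^{1/2}\big).
\end{equation}
For fixed $\lambda$, the right side can be made arbitrarily small. Since $|\widehat D_k|\lesssim_R1$, the second claim follows.

Put $H_x:=\sum_{k:\,e_k^-=x}\widehat D_k\widehat D_k^{\mathsf T}$. We show that $H_x$ is, for most $x$, the summand of a local statistic. When $e_k^-=x$, the vector $\widehat D_k$ is a function of $e_k$, of the set of edges inside $\Lambda_R(x)$ revealed before step $k$, and of their states. Suppose that $x$ is $(R,\ell')$-good, with fringe $T$ and bridge $b$. Edges inside $\Lambda_R(x)$ can then be examined only from vertices of $T$. The states of the edges out of these vertices, and the order in which they are examined, are determined by $(T,b)$. Thus $H_x=h(T-x,b-x)$ for a deterministic function $h$ with $|h|\lesssim_R1$.

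For a graph $K\ni x$, look for a connected induced subgraph $T\supset K\cap\Lambda_R(x)$, with at most $\ell'$ vertices, that is joined to the rest of $K$ by exactly one edge $b$. If there is one, choose it by a translation invariant rule and set $\hat f_x(K):=h(T-x,b-x)$. Otherwise set $\hat f_x(K):=0$. This depends only on $(K-x)\cap\Lambda_{R+r_0\ell'}$, so it defines a matrix of local statistics. If $|x|>r_0\ell'$, any such $T\subset\C$ avoids $0$ and is therefore a fringe. Hence $\hat f_x(\C)=H_x$ for every $(R,\ell')$-good $x$ with $|x|>r_0\ell'$. Only $O(N)$ central vertices have $|x|\le r_0\ell'$.

Now choose $\lambda$, $r'$, $\ell$, $\ell'$ large, in this order, and combine \eqref{eq:central}--\eqref{eq:D-approx} with Lemma~\ref{lem:LLN} for $\hat f$. For any $t_0,\eta>0$, we obtain a deterministic matrix $\Sigma_{t_0,\eta}$ such that, for each $t\le t_0$,
\[
\limsup_{N\to\infty}\p\Big(\Big|\frac{p_c(1-p_c)}{N^2}\sum_{k\le k_N}D_kD_k^{\mathsf T}-t\Sigma_{t_0,\eta}\Big|>\eta\Big)\le\eta.
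\]
Taking $t=1$ shows that these matrices converge as $\eta\to0$, to a limit that does not depend on $t_0\ge1$. The first claim follows.
\end{proof}

\begin{proof}[Proof of \eqref{cond-a}]
By Lemma~\ref{lem:bracket} and the martingale invariance principle \cite[Theorem VIII.3.33]{JS}, the process $(W_{\lfloor\Delta tN^2\rfloor}/N)_{t\ge0}$ converges in law, locally uniformly, to a Brownian motion $(\beta^1,\beta^2)$ with covariance $\Sigma$.

Let $\sigma_N:=\sum_{i\le N}\#\C^{[i]}$. By \eqref{eq:M-ends},
\begin{equation}\label{eq:hitting}
W_{\Delta\sigma_N}=\Big(\sum_{i\le N}F(\C^{[i]}),\,-N\Big),\qquad W_k^2\ge-N\quad\text{for }k\le\Delta\sigma_N.
\end{equation}
The variables $\sigma_N/N^2$ are tight by \eqref{eq:known}, so \eqref{eq:hitting} forces $\Sigma_{22}>0$. Let $\sigma$ be the hitting time of $-1$ by $\beta^2$. Almost surely $\beta^2$ goes below $-1$ immediately after $\sigma$. Hence \eqref{eq:hitting} gives $\sigma_N/N^2\to\sigma$, jointly with the convergence above. Write $\beta^1=c_1\beta^2+c_2\widetilde\beta$, where $\widetilde\beta$ is a standard Brownian motion independent of $\beta^2$. Then
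\[
\Big(\frac{\sigma_N}{N^2},\ \frac1N\sum_{i\le N}F(\C^{[i]})\Big)\xrightarrow{(d)}\big(\sigma,\ c_2\widetilde\beta_\sigma-c_1\big).
\]
Put $c_3:=\nu(\|\cdot\|)>0$. Applying the same result to the centered statistic $\|\cdot\|-c_3\#$ gives $\sum_{i\le N}\|\C^{[i]}\|=c_3\sigma_N+O_\p(N)$. Therefore
\[
\sum_{i\le\sqrt n}\Big(\frac{\|\C^{[i]}\|}n,\frac{F(\C^{[i]})}{\sqrt n}\Big)\xrightarrow{(d)}\big(c_3\sigma,\ c_2\widetilde\beta_\sigma-c_1\big).
\]
Since $\sigma$ is $\frac12$-stable, the limit is infinitely divisible. Its L\'evy measure is $av^{-3/2}\,dv\,\p(\sqrt v\,{\tt g}_\kappa\in dy)$ on $(0,\infty)\times\R$, for some $a>0$ and $\kappa:=c_2^2/c_3$. By the convergence criterion for i.i.d.\ arrays \cite[Chapter 15]{Kal}, $\sqrt n$ times the law of one summand converges to this measure, vaguely away from the origin. Testing against $e^{iuv}\phi(v,y)$ gives \eqref{cond-a}.
\end{proof}

\section{Conditioning on the exact size: proofs of \eqref{cond-b} and \eqref{cond-c}}\label{s:exact}

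\subsection{Three estimates}

\begin{lemma}\label{lem:tails}
Estimate \eqref{cond-b} holds. Moreover, for all $n,L,s,k\ge1$,
\[
\p\Big(\#\C\le4n,\ \sum_{x\in\C}(\Gamma_x^s)^2>Ln\Big)\lesssim_kn^{-1/2}L^{-k}.
\]
\end{lemma}

\begin{proof}
Take $k$ integer and $R^2:=\sqrt nL^k$. By \eqref{eq:known}, we may restrict to $\{\C\subset\Lambda_R\}$. On the displayed event, H\"older's inequality gives $\sum_x(\Gamma^s_x)^{4k}\gtrsim_knL^{2k}$. By \eqref{eq:moments} and Markov's inequality, this has probability $\lesssim_kR^2/(nL^{2k})=n^{-1/2}L^{-k}$.

On $\{\#\C\le4n,\ \C\subset\Lambda_R\}$, the variable $F(\C)$ equals the martingale sum
\[
\sum_{i\le4\Delta n}\1_{\{i\le\Delta\#\C,\ e_i^-\in\Lambda_R\}}(M_i^1-M_{i-1}^1).
\]
By the inequalities of Burkholder, H\"older and Jensen, the $2k$-th moment of this sum is $\lesssim_kn^{k-1}\e[\sum_{x\in\C\cap\Lambda_R}\Gamma_x^{2k}]\lesssim_kn^{k-1}R^2$. Markov's inequality gives \eqref{cond-b}.
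\end{proof}

In the rest of this section, edges are marked with probability $\eps:=n^{-1/2}$. Given $L$, call a vertex \emph{heavy} if its $\omega'$-cluster has at least $n/L$ vertices. Let $\Theta$ be the number of heavy vertices of $\C$.

\begin{lemma}\label{lem:heavy}
There is a constant $L_0$ such that, for $L_0\le L\le n$,
\[
\p\big(\Theta=0,\ \#\C\ge n/(2\Delta)\big)\lesssim\sqrt{L/n}\,e^{-L/(2\Delta)}.
\]
\end{lemma}

\begin{proof}
Put $k:=n/L$. By \eqref{eq:known}, $\e[e^{2(\#\C\wedge k)/k}]\le1+c_0k^{-1/2}$ for a constant $c_0$. For a finite set $S$ and $y\in S$, restrict $\omega$ and $\omega'$ to $S$, and let $B$ be the $\omega$-cluster of $y$. Let $X_{S,y}:=e^{\#B/k}$ if all $\omega'$-clusters in $B$ have fewer than $k$ vertices, and $X_{S,y}:=0$ otherwise.

We claim that $\e[X_{S,y}]\le1+c_0k^{-1/2}$, by induction on $\#S$. Condition on the $\omega'$-cluster $K$ of $y$, and inspect its boundary edges one by one. Each is open with probability $\lesssim\eps$. If it is open and leads to a vertex not yet reached, it attaches a fresh cluster in a smaller set, and $X_{S,y}$ is multiplicative over these clusters. Thus, for a constant $c$,
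\[
\e[X_{S,y}\mid K]\le\1_{\{\#K<k\}}\,e^{\#K/k}\big(1+c\,\eps k^{-1/2}\big)^{\Delta\#K}.
\]
Since $\eps k^{-1/2}=L^{-1/2}/k$, this is at most $e^{2(\#K\wedge k)/k}$ for large $L$, which proves the claim.

Let $S\uparrow\z^d$ and note that $\p(\Theta>0)\le\p(\#\C\ge k)$. We get $\e[(e^{\#\C/k}-1)\1_{\{\Theta=0\}}]\lesssim k^{-1/2}$, and Markov's inequality concludes.
\end{proof}

For a fixed graph $K$, let $\partial K$ be the set of oriented edges from $K$ to its complement, and write $B_e:=\C^K(e^+)$.

\begin{lemma}\label{lem:boundary}
If $L\ge 1$, $\#K\ge n/L$ and $\sum_{x\in K}\Gamma_x(K)^2\le Ln$, then for every $j\ge1$,
\[
\sum_{e\in\partial K}\p(\#B_e\ge j)\gtrsim\frac n{L^7\sqrt j}.
\]
\end{lemma}

\begin{proof}
Put $\pi_e:=\p(\#B_e\ge j)\lesssim j^{-1/2}$. Colour each vertex green with probability $1/k$, independently. By \eqref{eq:known}, a given $y\in K$ is connected to a green vertex with probability $\gtrsim k^{-1/2}$. Also $B_e$ contains a green vertex with probability at most $\e[\#\C\wedge j]/k+\pi_e\lesssim\sqrt j/k+\pi_e$. Decompose a path from $y$ to a green vertex at its last visit to $K$. By BK,
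\[
k^{-1/2}\lesssim\frac{\Gamma_y(K)}k+\sum_{e\in\partial K}w(y-e^-)\Big(\frac{\sqrt j}k+\pi_e\Big).
\]
Summing over $y\in K$ gives
\[
\frac n{L\sqrt k}\lesssim\frac{Ln\sqrt j}k+\sum_e\Gamma_{e^-}(K)\pi_e.
\]
Take $k$ to be a large constant times $L^4j$. Then $\sum_e\Gamma_{e^-}(K)\pi_e\gtrsim n/(L^3\sqrt j)$. By the Cauchy--Schwarz inequality, the square of this sum is $\lesssim Lnj^{-1/2}\sum_e\pi_e$, and the lemma follows.
\end{proof}

\subsection{The Fourier estimate}

\begin{proposition}\label{P:fourier}
Estimate \eqref{cond-c} holds, with a constant that is unchanged when $\phi$ is translated in its second variable.
\end{proposition}

\begin{proof}
Put $\rho:=n|\theta|\le\pi n$. Since $|\psi_n|\lesssim_\phi n^{-1/2}$, we may assume that $\rho$ is large. Set $L:=\rho^{1/200}$, $h:=\lceil\rho^{1/3}\rceil$ and
\[
(j,j'):=\begin{cases}\big(L^{-16}/|\theta|,\ 1/(\Delta|\theta|)\big),&\text{if }|\theta|\le L^{-16},\\(1,1),&\text{otherwise},\end{cases}\qquad s:=L^4j^{1/4}.
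\]
In both cases $1\le j\le j'\le\pi n/\rho$. Call a quantity \emph{negligible} if it is $\lesssim_{k,\phi}n^{-1/2}L^{-k}$ for every $k$. We show that $\psi_n(\theta)$ is negligible. The idea is to find $h$ pieces of size about $1/|\theta|$ that are attached to the cluster by independent coin flips.

\smallskip
\emph{Step 1: moving the root.} Let $\Psi$ be the random variable whose expectation is $\psi_n(\theta)$. It is a translation invariant function of $\C$, and it vanishes unless $n/(2\Delta)\le\#\C\le3n$. By Lemma~\ref{lem:heavy}, $\e[\Psi\1_{\{\Theta=0\}}]$ is negligible. Translating $x$ to the origin in each term,
\begin{equation}\label{eq:reroot}
\e[\Psi\1_{\{\Theta>0\}}]=\sum_x\e\Big[\frac\Psi\Theta\1_{\{x\in\C,\ x\text{ heavy}\}}\Big]=\e\Big[\Psi\,\frac{\#\C}\Theta\,\1_{\{\#\C'\ge n/L\}}\Big].
\end{equation}
The last integrand is $\lesssim_\phi L$, and $\p(\#\C'\ge n/L)\lesssim\sqrt{L/n}$. Put $K:=\C'$. By Lemma~\ref{lem:tails}, up to a negligible error we may restrict the last expectation to the event
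\begin{equation}\label{eq:regular}
\frac nL\le\#K\le3n,\qquad\sum_{x\in K}\Gamma_x(K)^2\le Ln,\qquad\sum_{x\in K}\Gamma^s_x(K)^2\le Ln.
\end{equation}

\smallskip
\emph{Step 2: finding switches.} Condition on $K$ satisfying \eqref{eq:regular}. The edges not touching $K$ keep their original law. The edges of $\partial K$ are independently marked with probability $\eps/(1-q)\asymp\eps$. The marked ones are open with probability $p_c$, and the others are closed. Call $e\in\partial K$ a \emph{switch} if
\begin{enumerate}
\item $j\le\#B_e\le j'$ and $B_e\subset\Lambda_s(e^+)$;
\item $e$ is marked, and no other edge between $K$ and $B_e$ is marked.
\end{enumerate}
This definition does not involve the states of the marked edges touching $K$.

The expected number of edges satisfying (1) is $\gtrsim n/(L^7\sqrt j)$. When $|\theta|\le L^{-16}$, this follows from Lemma~\ref{lem:boundary}, because $\#\partial K\lesssim n$ and, by \eqref{eq:known},
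\[
\p(\#B_e>j')+\p\big(B_e\not\subset\Lambda_s(e^+)\big)\lesssim\frac1{L^8\sqrt j}.
\]
Otherwise it follows from the same lemma and $\p(\#B_e=1)\ge(1-p_c)^\Delta$. The expected number of pairs of distinct marked edges $e,\tilde e\in\partial K$ with $B_e=B_{\tilde e}$ is $\lesssim\eps^2\sum_{x\in K}\Gamma_x(K)\le L$. Since $\eps n/\sqrt j\ge\sqrt{\rho/\pi}$, the expected number of switches is $\gtrsim\sqrt\rho/L^7$.

Partition $\z^d$ into cubes with $\lceil s\rceil$ sites per side, and assign $e$ to the cube containing $e^-$. Distinct switches have disjoint clusters $B_e$. By BK and \eqref{eq:regular}, the expected number of pairs of distinct switches in a common cube is
\[
\lesssim\frac{\eps^2}j\,\#\{(x,y)\in K^2:|x-y|\le s\}\lesssim\frac{\eps^2s^4}j\sum_{x\in K}\Gamma_x^s(K)\lesssim L^{17}.
\]
By Bonferroni's inequality, the expected number of cubes containing a switch is still $\gtrsim\sqrt\rho/L^7$, which is much larger than $h$.

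Split the cubes into $10^d$ classes, so that cubes in one class are at distance at least $9s$ from each other. For some class, depending on $K$, the same lower bound holds. Whether a cube contains a switch depends only on edges within distance $2s$ of it, so these events are independent within a class. By Chernoff's bound, with conditional probability at least $1-e^{-h}$, there are switches $e_1,\dots,e_h$ whose clusters $B_{e_i}$ are at mutual distances greater than $2r$. The complementary event contributes negligibly to \eqref{eq:reroot}. We select $e_1,\dots,e_h$ by a fixed rule, using only $K$, the marks and the edges not touching $K$.

\smallskip
\emph{Step 3: averaging over the switches.} Let $\G$ be generated by the marks, the selected edges, and the states of all other edges. Given $\G$, the variables $\xi_i:=\1_{\{e_i\in\omega\}}$ are independent Bernoulli$(p_c)$, and $B_{e_i}\subset\C$ if and only if $\xi_i=1$. Since $j'<n/L$, the variable $\Theta$ is $\G$-measurable. No box $\Lambda_r(x)$ meets two of the $B_{e_i}$. Hence, with $\G$-measurable coefficients,
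\[
\#\C=v_0+\sum_{i=1}^h\xi_iv_i,\qquad\|\C\|=b_0+\sum_{i=1}^h\xi_ib_i,\qquad F(\C)=y_0+\sum_{i=1}^h\xi_iy_i.
\]
For $i\ge1$ we have $v_i=\#B_{e_i}$ and $v_i\le b_i\le\Delta v_i$, with $b_i=1$ if $v_i=1$. By the choice of $j$ and $j'$,
\begin{equation}\label{eq:phase}
L^{-16}\le|\theta|b_i\le\pi.
\end{equation}
We may assume that $v_0\le3n$, since otherwise $\Psi=0$. Then $\#\C\le3n+hj'\le4n$.

Let $\mathcal B\in\G$ be the event that all the above holds and that $|y_i|>L^{-18}\sqrt n$ for at least $h/2$ indices $i\ge1$. On $\mathcal B$, the Kolmogorov--Rogozin inequality \cite{Rog} shows that $F(\C)$ lies in a given interval of length $L^{-18}\sqrt n$ with conditional probability $\lesssim h^{-1/2}$. Since $L^{19}h^{-1/2}$ is small, $\p(|F(\C)|>L\sqrt n\mid\G)\ge\frac12$ on $\mathcal B$. By \eqref{cond-b}, $\p(\mathcal B)$ is negligible.

Suppose now that $\mathcal B$ fails, and let $|u|,|t|\le L$. By \eqref{eq:phase}, at least $h/2$ of the numbers $\alpha_l:=(\theta+u/n)b_l+ty_l/\sqrt n$ have modulus in $[\frac12L^{-16},\frac32\pi]$. For these, $|1-p_c+p_ce^{i\alpha_l}|\le\exp(-cL^{-32})$. Expanding $\#\C$ removes at most one factor from each product, so
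\[
\Big|\e\Big[\frac{\#\C}\Theta\,e^{i(\theta+u/n)\|\C\|+itF(\C)/\sqrt n}\,\Big|\,\G\Big]\Big|\le4L\exp\big(-c(h/2-1)L^{-32}\big)\lesssim_kL^{-k}.
\]
For all other $(u,t)$ the left side is at most $4L$. Write $\phi(v,y)=\iint\widehat\phi(u,t)e^{iuv+ity}\,du\,dt$. The function $|\widehat\phi|$ decays faster than any power, and it is unchanged when $\phi$ is translated. Hence $|\e[\Psi\,\#\C/\Theta\mid\G]|\lesssim_{k,\phi}L^{-k}$ for every $k$. Multiplying by $\p(\#\C'\ge n/L)$, we conclude that \eqref{eq:reroot} is negligible.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main}]
By Fourier inversion on $\z$,
\begin{equation}\label{eq:inversion}
n^{3/2}\,\e\Big[\phi\Big(1,\frac{F(\C)}{\sqrt n}\Big)\1_{\{\|\C\|=n\}}\Big]=\frac1{2\pi}\int_{-\pi n}^{\pi n}e^{-iu}\sqrt n\,\psi_n(u/n)\,du.
\end{equation}
By \eqref{cond-a}, \eqref{cond-c}, dominated convergence and Fourier inversion on $\R$, the right side tends to $a\,\e[\phi(1,{\tt g}_\kappa)]$.

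Next take $\phi\ge0$ with $\phi(1,\cdot)\ge1$ on $[0,1]$, and translate it by $y$ in the second variable. By \eqref{cond-b} and Proposition~\ref{P:fourier}, the integrand in \eqref{eq:inversion} is $\lesssim_k\min\{(1+|u|)^{-2},(1+|y|)^{-2k}\}$. Hence
\[
n^{3/2}\,\p\big(\|\C\|=n,\ F(\C)/\sqrt n\in[y,y+1]\big)\lesssim_k(1+|y|)^{-k}.
\]
These two facts imply that, for every continuous $\varphi$ of at most polynomial growth,
\[
n^{3/2}\,\e\big[\varphi\big(F(\C)/\sqrt n\big)\1_{\{\|\C\|=n\}}\big]\to a\,\e[\varphi({\tt g}_\kappa)].
\]
Dividing by the case $\varphi=1$ gives \eqref{eq:main}.
\end{proof}

\section{Non-triviality of $\kappa$: proof of \eqref{eq:positive}}\label{s:positive}

Recall that $F$ is centered. If $F$ is bounded on finite connected subgraphs, then clearly $\kappa=0$. Conversely, assume that $\kappa=0$.

Let $K$ be a finite connected subgraph, translated so that $0\in K\subset\{x_1\le0\}$. Let $\widetilde K$ be the segment of the first axis with $0\in\widetilde K\subset\{x_1\le0\}$ and $\|\widetilde K\|=\|K\|$. Choose an integer $R$ with $K\cup\widetilde K\subset\Lambda_{R-3r}$, and let $J$ be the segment of the first axis from $0$ to $(R+1,0,\dots,0)$. Put $P:=K\cup J$ and $\widetilde P:=\widetilde K\cup J$.

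Say that $P$ \emph{occurs} at $x$ in a connected graph $H$ if the edges of $H$ touching $\Lambda_R(x)$ are exactly those of $P+x$. Let $O(H)$ and $\widetilde O(H)$ count the occurrences of $P$ and $\widetilde P$. Both are local statistics.

\begin{lemma}\label{lem:pattern}
We have $\nu(O)>0$ and $F(P)=F(\widetilde P)$.
\end{lemma}

\begin{proof}
Suppose that $0\leftrightarrow x$ and $|x|>R+r_0$. Open all edges inside the shell $\Lambda_{R+r_0}(x)\setminus\Lambda_R(x)$, and set the edges touching $\Lambda_R(x)$ according to $P+x$. Then $P$ occurs at $x$ in $\C$. Only boundedly many edges have been changed, so this occurrence has $\p_q$-probability $\gtrsim_R\tau_q(x)$ for $q\in[p_c/2,p_c)$. Summing over $x$ and using Lemma~\ref{lem:mixing}, we get $\nu(O)>0$.

The probability that $\C$ is a translate of $H$ is $\#H\cdot\pi(H)$. Here $\pi(H)$ has a factor $p_c$ for each edge of $H$, and a factor $1-p_c$ for each other edge touching $H$. Replacing one occurrence of $P$ by $\widetilde P$ preserves connectedness and size. It multiplies $\pi$ by a constant $\gamma>0$, and it adds $\delta_0:=F(\widetilde P)-F(P)$ to $F$. It is a bijection between translation classes of connected graphs with a distinguished occurrence of $P$ and those with a distinguished occurrence of $\widetilde P$. Therefore, evaluating all statistics at $\C^{(n)}$, for every function $g$,
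\[
\e\Big[\frac{\widetilde O\,g(F)}{\#\C^{(n)}}\Big]=\gamma\,\e\Big[\frac{O\,g(F+\delta_0)}{\#\C^{(n)}}\Big].
\]
By \eqref{eq:main}, $O/\#\C^{(n)}\to\nu(O)$ in $L^1$, and similarly for $\widetilde O$. So the choice $g=1$ shows that $\widetilde O-\gamma O$ is centered. The choice $g(y)=y$ gives
\[
\gamma|\delta_0|\,\e\Big[\frac O{\#\C^{(n)}}\Big]=\Big|\e\Big[\frac{(\widetilde O-\gamma O)F}{\#\C^{(n)}}\Big]\Big|\le\frac\Delta n\,\e\big[(\widetilde O-\gamma O)^2\big]^{1/2}\,\e[F^2]^{1/2}.
\]
By \eqref{eq:main}, the two second moments are $\lesssim_{K,R}n$ and $o(n)$ respectively, since $\kappa=0$. Letting $n\to\infty$ gives $\gamma|\delta_0|\nu(O)=0$, so $\delta_0=0$.
\end{proof}

Since $K\subset\{x_1\le0\}$, the number of pairs in $K\times(J\setminus\{0\})$ at distance at most $r$ is bounded independently of $K$ and $R$. The same holds for $\widetilde K$. The bound \eqref{eq:additive} also holds for $F$, so Lemma~\ref{lem:pattern} gives $|F(K)-F(\widetilde K)|\lesssim1$.

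On a segment, all but boundedly many terms of \eqref{def-F} take the same value $m'$. Thus $|F(K)-m'\|K\||\lesssim1$ for every finite connected $K$, and \eqref{eq:main} forces $m'=0$. This proves \eqref{eq:positive} and completes the proof of Theorem~\ref{T:main}.\qed

\end{document}
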